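# Finite H-spaces are piecewise linear manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every connected H-space with finitely generated integral homology is homotopy equivalent to a closed piecewise linear manifold. Nothing is assumed about the fundamental group or about associativity. On the chain level, the H-space is treated as the total space of a torus fibration. This gives it a simple structure and reduces its surgery obstruction to contributions of cyclic groups.

## 0. Introduction

Let $X$ be a connected H-space of the homotopy type of a CW-complex. The multiplication is only required to have a unit up to homotopy. We call $X$ *quasi-finite* if $\bigoplus_iH_i(X;\mathbb Z)$ is finitely generated. Such a space satisfies Poincaré duality [B2], and its Spivak fibration is trivial [BS]. Whether it has the homotopy type of a closed manifold is one of the oldest questions of surgery theory. We answer it in the piecewise linear, and hence in the topological, category.

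**Theorem 0.1.** *Every quasi-finite H-space is homotopy equivalent to a closed PL manifold.*

The simply connected case goes back to Browder [B3]. Cappell and Weinberger [CW] obtained topological manifolds for finite H-spaces whose fundamental group is a $p$-group with $p$ odd, and for certain infinite fundamental groups. Smooth models are known for H-spaces in the genus of a Lie group, by Pedersen [P], and for loop spaces, by Bauer, Kitchloo, Notbohm and Pedersen [BKNP]. Those proofs present $X$ as a circle fibration, which for loop spaces requires $p$-compact groups. We do not settle the smooth question.

Our starting point is the work of Lück, Schick and Thielmann [LST]. They build a simple structure on the total space of a fibration from the fibres over the cells of the base, and they compute its torsion from the resulting filtration. For $\pi=\pi_1X$ finite we embed $\pi$ in a torus $T$ and apply this idea to $T/\pi\to X\to X/T$. No space $X/T$ is available, but a suitable chain complex is. It yields a weakly simple structure on $X$.

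For a $2$-group $\pi$, the duality form then comes from the base up to one error term for each cyclic factor of $\pi$. We show that such terms do not obstruct surgery.

Two deep results will be used. The first is the loop space theorem of Lin and Kane [L1, L2, K2], in the form given in [K1, Theorem 1.1]. For $p=2$ we write $P^\ell=Sq^{2\ell}$.

**Theorem 0.2.** *The mod $p$ cohomology algebra of a simply connected finite H-space is generated by classes of odd degree and classes $\beta P^\ell a$ with $|a|=2\ell+1$.*

The second is the calculation of the oriented surgery groups of finite abelian groups [W2, HT] and of their assembly maps [HMTW], [HÜ, Theorem A]. We write $L'$ for the weakly simple groups. An element is *assembled* if it comes from $H_m(BG;\mathbf L(\mathbb Z))$.

**Theorem 0.3.** *Let $G$ be a finite abelian group, and a $2$-group in (2)–(4).*

1. *The torsion subgroup of $L'_m(\mathbb ZG)$ is a $2$-group. It is the kernel of the multisignature and is induced from the Sylow $2$-subgroup.*
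2. *For $j>0$, assembly vanishes on $H_j(G;L_{m-j}(\mathbb Z))$ unless $j\le2$ and $m-j\equiv2 \pmod 4$. It is injective on $H_1(G;L_2(\mathbb Z))$.*
3. *The torsion of $L'_m(\mathbb ZG)$ is assembled if $G$ is cyclic, if $m\equiv2\pmod4$, or if $m\equiv0\pmod 4$ and $G$ has rank two. For $G=(\mathbb Z/2)^k$ we have $L'=L^h$, and the torsion of $L'_0$ is $0$ for $k\le2$ and $\mathbb Z/2$ for $k=3$.*
4. *We have $L'_0(\hat{\mathbb Z}_2G)=0$. The fibre $\mathbf R(G)$ of $\mathbf L'(\mathbb ZG)\to\mathbf L'(\hat{\mathbb Z}_2G)$ is unchanged by inverting $2$ in both rings, and it splits over the irreducible rational representations. The summand of a real character has homotopy $\mathbb Z\oplus\mathbb Z/2$ in degrees divisible by four and zero otherwise. Its torsion comes from $5\in K_1(\hat{\mathbb Q}_2)$ through the Rothenberg sequence. The other summands have torsion-free homotopy in even degrees only.*

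The sections are:

1. Differential Hopf algebras
2. Transgressive generators
3. The simple structure
4. The duality form
5. Assembly from cyclic factors
6. The surgery obstruction

## 1. Differential Hopf algebras

In this section a Hopf algebra is a finite-dimensional, connected, associative, graded commutative $\mathbb F_p$-algebra with a multiplicative counital coproduct $\Delta$. Coassociativity is not assumed, and $\bar\Delta$ is the reduced coproduct. By Borel's theorem [MM], such an algebra is a tensor product of monogenic algebras. Our lemmas are in the spirit of [B4].

Call a Hopf subalgebra $D\subset E$ *co-exterior* if $E/D^+E$ is exterior on odd generators. Call it a *base* if, in addition, it lies in even degrees and contains the squares of all odd elements. By Borel's theorem, the last two conditions suffice when $E$ is generated by $D$ and odd elements. Let $q:E\to E/D^+E$ be the projection, let the $e_i$ lift exterior generators, and let $e_I$ denote their square-free monomials.

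**Lemma 1.1.** *Let $D\subset E$ be co-exterior.*

1. *The $e_I$ form a $D$-basis of $E$.*
2. *An even element $a$ with $\bar\Delta a\in D\otimes D$ lies in $D$.*
3. *Let $D$ be a base and $F\subset E^{\rm odd}$ a $D$-submodule with $\Delta F\subset F\otimes D+D\otimes F$. Then $q(F)$ embeds in the indecomposables. If the $e_i$ include elements of $F$ mapping to a basis of $q(F)$, then $F\subset\sum De_i$.*

*Proof.* The $e_I$ span. Let $a=\sum d_Ie_I$, and let $t$ be the least degree of a non-zero coefficient. The component of $(1\otimes q)\Delta a$ of left degree $t$ is
$$\sum_{|d_I|=t}d_I\otimes q(e_I)\ne0.\tag{1.2}$$
This proves (1). Filtering by word length shows that non-zero primitives of $E/D^+E$ are indecomposable, hence odd.

In (2) we therefore have $q(a)=0$ and $(1\otimes q)\Delta a=a\otimes1$. Apply (1.2) to $a-d_\emptyset$.

In (3), $q(F)$ is primitive. Subtract from $a\in F$ the terms $d_ie_i$ with $e_i\in F$. The remainder is sent into $E\otimes(\mathbb F_p+q(F))$, so it vanishes by (1.2). ∎

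**Lemma 1.3.** *Let $(E,\beta)$ be a differential Hopf algebra with $|\beta|=1$, and let $D$ be a base with $\beta D=0$. The $e_i$ can be changed by decomposables so that $\beta e_i\in D$. The image of $D$ is a base of $H(E)$.*

*Proof.* First suppose that all $c_i=\beta e_i$ lie in $D$. Then $E$ is the Koszul complex of the $c_i$ over $D$. The image $D'=D/(c)$ of $D$ is a Hopf algebra, so $D$ and $D'$ are both complete intersections.

Write $D=S/(f)$ with $S$ polynomial and $f$ a regular sequence. A homogeneous change of basis turns $(f,c)$ into a regular sequence followed by zeros. Hence the Koszul homology is exterior over $D'$ on cycles of word length one. The product of $E$ differs from the Koszul product by terms of smaller word length. Thus $D'$ is a base.

In general, induct on $|e_j|$. Let $E'$ be generated by $D$ and the $e_i$ of smaller degree. Then $\bar\Delta e_j\in E'\otimes E'$, so $\beta e_j\in E'$ by Lemma 1.1(2). Its class in $H(E')$ is even and primitive, and therefore comes from $D$. Subtracting a suitable element of $E'$ from $e_j$ completes the induction. ∎

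## 2. Transgressive generators

We now decompose the cochains of the universal covering at each prime. From here on $X$ is quasi-finite, of formal dimension $m$, with $\pi=\pi_1X$ finite. Write $\pi=C_1\times\dots\times C_n\subset T=(S^1)^n$ with the $C_i$ cyclic and $n$ minimal. Then $H^*(BT;\mathbb Z)=\mathbb Z[y_1,\dots,y_n]$, and $X\to B\pi\to BT$ is an H-map.

For $G=\pi$ or $T$, a *$G$-complex* is an object of the derived $\infty$-category of local systems on $BG$. Tensor products and duals are derived and taken over $\mathbb Z$. We write $H_G^*$ for the cohomology of homotopy fixed points. The $\pi$-complex $A=C^*(\tilde X)$ has trivial action on its cohomology.

Put $\Gamma=H^{\rm ev}(BT,X;\mathbb Z)$. An element $g\in\Gamma^{2q}$ has restrictions $\kappa(g)\in\mathbb Z[y]$ and $\rho(g)\in H^{2q-1}(\tilde X)$, and $\rho$ vanishes on $(y)\Gamma$. We use two kinds of $T$-complexes with $\pi$-maps to $A$.

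* $K(g)$ is the cofibre of $\kappa(g):\mathbb Z[-2q]\to\mathbb Z$, as in [BC]. The class $g$ gives a map $K(g)\to A$ hitting $1$ and $\rho(g)$.
* For $w\in H^d(X;\mathbb F_p)$, $M_w$ is $\mathbb F_p[-d-1]$ with trivial action. The class $w$ gives a map $M_w\to A$, whose reduction mod $p$ hits $w$ and $\beta w$.

Their tensor products map to $A$ by the cup product.

Fix a prime $p$. For the rest of this section we omit the coordinates with $p\nmid|C_i|$, so that $n$ is the $p$-rank. Put $H=H^*(X;\mathbb F_p)$ and $\tilde H=H^*(\tilde X;\mathbb F_p)$.

The algebra $H^*(\pi;\mathbb F_p)$ is free over $\mathbb F_p[y]$ on the square-free monomials $x_I$ in its degree one generators. It is primitively generated and injects into $H$ in degrees at most two. Its image is therefore
$$B=H^*(\pi;\mathbb F_p)/(\lambda_1^{q_1},\dots,\lambda_n^{q_n}),$$
where the $\lambda_j$ form a basis of the linear forms in $y$ and the $q_j>1$ are powers of $p$.

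If $\pi$ is a $p$-group, we choose coordinates with $\lambda_j=y_j$. This is possible because the flags defined by height and by order have a common adapted basis.

Choose $z_j\in H^{2q_j}(BT,X;\mathbb F_p)$ over $\lambda_j^{q_j}$. The next lemma is due to Browder [B1].

**Lemma 2.1.** *The algebra $H''=H/B^+H$ embeds in $\tilde H$, and the square-free monomials in the $\rho(z_j)$ form an $H''$-basis.*

*Proof.* Form $\bigotimes K(z_j)$ over $\mathbb F_p$. Its $\pi$-cohomology is $B$, and $H$ is free over $B$. Multiplication by a basis gives a map from a sum of its shifts to $A/p$ which is an isomorphism on $H^*_\pi$. The cone is acyclic, since its lowest non-zero cohomology group would have non-zero invariants. ∎

In particular $\tilde X$ is quasi-finite. Since $P^{q_j-1}\lambda_j^{q_j}=0$, we have $P^{q_j-1}z_j=\delta v_j$ for a unique $v_j\in H$. Let $\hat\beta$ be the integral Bockstein. Let $\mathcal C\subset H^{\rm ev}(X;\mathbb Z_{(p)})$ be the subalgebra generated by
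$$y_i,\qquad\hat\beta v_j,\qquad\hat\beta P^\ell a\quad(a\in H^{2\ell+1}),$$
and let $D$ be its image in $H$. This ring plays the role of the Chow ring of a Lie group [Kac].

**Lemma 2.2.**

1. *The coproduct maps $\mathcal C$ into the image of $\mathcal C\otimes\mathcal C$, and $D$ is a base of $H$.*
2. *We have $\mathcal C\cap p^kH^*(X;\mathbb Z_{(p)})=p^k\mathcal C$ for all $k$.*
3. *Modulo decomposables, every odd class of $H$ equals a class $e$ with $\hat\beta e\in\mathcal C$.*

*Proof.* (1) Let $H_0\subset H''$ be generated by the image of $D$ and the odd classes. It contains $\beta P^{q_j-1}\rho(z_j)$, which is $\rho(z_j)^2$ if $p=2$. By Theorem 0.2 and induction on degree, the monomials of Lemma 2.1 span $\tilde H$ over $H_0$. Hence $H_0=H''$, and $H$ is generated by $D$ and odd classes. It follows that $D$ contains all $p$-th powers.

Let $|a|=2i+1$ and $|b|=2j$. The Cartan formula gives $P^{i+j}(a\otimes b)=P^ia\otimes b^p$, with the additional integral class $a^2\otimes Sq^{2j-1}b$ if $p=2$. Thus $\hat\beta P^\ell$ maps $(H\otimes H)^{2\ell+1}$ into the image of $\mathcal C\otimes\mathcal C$.

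Since $\lambda_j^{q_j}$ is primitive, the reduced coproduct of $z_j$ is $\delta u$ for some $u\in H\otimes H$. Therefore $\bar\Delta v_j=P^{q_j-1}u$. This proves (1).

Lemma 1.3 now shows that the image $D_k$ of $\mathcal C$ is a base of each page $E_k$ of the Bockstein spectral sequence.

(2) Induct on the degree of $c=p^kw\in\mathcal C$. In lower degrees $\mathcal C$ is a direct summand, so $\bar\Delta c$ is $p^k$ times a class from $\mathcal C\otimes\mathcal C$. Hence $\bar\Delta w\in D_{k+1}\otimes D_{k+1}$, and $w\in D_{k+1}$ by Lemma 1.1(2). This gives $c\in p^k\mathcal C+p^{k+1}H^*(X;\mathbb Z_{(p)})$. Iterate and use finite generation.

(3) Suppose that $e$ survives to $E_k$. By Lemma 1.3 we can subtract a decomposable surviving class so that $\beta_ke\in D_k$. By (2), $\beta_ke$ is represented by some $c\in\mathcal C$ with $p^kc=0$. Choose $e'$ with $\hat\beta e'=p^{k-1}c$. Then $e-e'$ survives to $E_{k+1}$. After finitely many steps the remaining class is integral. ∎

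For $p=2$ write $Sq_ia=Sq^{|a|-i}a$ and put $F=D\cdot Sq_1H$. For odd $p$ put $F=D\cdot H^1$. In both cases $F$ contains the $x_i$ and $\hat\beta F\subset\mathcal C$. By the Cartan formula, Lemma 1.1(3) applies to $F$.

We can therefore choose generators $x_1,\dots,x_n,e_{n+1},\dots,e_r$ of $H$ over $D$ with the following properties. Put $U=\sum De_i$, and let $H'$ be the algebra generated by $D$ and $U$. Then
$$H=\bigoplus_Ix_IH',\qquad\hat\beta U\subset\mathcal C,\qquad F\subset U+\sum Dx_i.\tag{2.3}$$

Since $\beta$ lowers word length by one, $D\cap\beta H$ is the ideal generated by the $\beta x_i$ and $\beta e_i$. By Lemma 2.2(2) and Nakayama's lemma, the $y_i$ and $\hat\beta e_i$ generate $\mathcal C$. Writing $\mathcal P$ for the image of $\mathbb Z_{(p)}[y]$, we obtain
$$\mathcal C=\mathcal P+\hat\beta U,\qquad p\mathcal C=p\mathcal P.\tag{2.4}$$

**Proposition 2.5.** *There are $g_1,\dots,g_r\in\Gamma$ and, for $i>n$, elements $\xi_i\in U$ and finite sets $W_i\subset U$, such that modulo $p$*
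$$\kappa(g_j)=\lambda_j^{q_j}\quad(j\le n),\qquad g_i=\delta\xi_i\quad(i>n).$$
*For any $g_i$ with these reductions, the map*
$$\bigotimes_{j\le n}K(g_j)\otimes\bigotimes_{i>n}\Big(K(g_i)\oplus\bigoplus_{w\in W_i}M_w\Big)\longrightarrow A$$
*is a $p$-local equivalence. In particular, $r$ is the rank of $X$.*

*Proof.* By Lemma 2.2(2) and (2.4), a lift of $\lambda_j^{q_j}$ to $\mathcal C$ lies in $p\mathcal P$. This gives $g_j$ for $j\le n$.

Write $D/(y)=\bigotimes\mathbb F_p[t_i]/(t_i^{h_i})$ by Borel's theorem. By (2.4), $\beta U$ maps onto its augmentation ideal. After a change of $D$-basis in $U$, each $e_i$ satisfies either $\beta e_i=t_i$ or $\beta e_i=0$ in $H''=H'/(y)$. In the first case put
$$\xi_i=e_it_i^{h_i-1},\qquad W_i=\{e_it_i^k:0\le k\le h_i-2\},$$
using a lift of $t_i$ to $D$. In the second put $\xi_i=e_i$ and $W_i=\emptyset$.

Then $\hat\beta\xi_i\in(y,p)\mathcal C\subset\mathcal P+\hat\beta((y)U)$. Change $\xi_i$ by an element of $(y)U$ so that $\hat\beta\xi_i\in\mathcal P$. Now $\delta\xi_i$ has an integral lift $g_i$. By Lemma 2.1, the displayed map is an isomorphism on mod $p$ cohomology. ∎

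Note that the second case occurs whenever $p\nmid|\xi_i|+1$.

**Lemma 2.6.** *If $r=n>0$, then $\pi$ is an elementary abelian $p$-group.*

*Proof.* All rational generators have degrees $2p^k-1$ with $k\ge1$. Proposition 2.5 at the other primes shows that $\pi$ is a $p$-group.

Now $D=\mathbb F_p[y]/(y_j^{q_j})$, and $D_2$ is obtained by killing the $y_j$ with $|C_j|=p$. Suppose $|C_j|>p$. Then $a=y_j^{q_j/p}$ is non-zero in $D_2$. Write $y_j^{q_j}=pw$ with $w\in\mathcal C$. In $D_2\otimes D_2$ we get
$$\bar\Delta w=\sum_{0<i<p}\tfrac1p\tbinom pi\,a^i\otimes a^{p-i}.$$
An element $u$ of the dual algebra with $\langle u,a\rangle=1$ then has $\langle u^p,w\rangle=(p-1)!\ne0$. This is impossible, because that dual lies in a divided power algebra. ∎

## 3. The simple structure

In this section we pass from the individual primes to $\mathbb Z$. Assume $r\ge2$, and let $n$ again be the dimension of $T$.

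A $T$-complex is *finite* if it is built from finitely many free cells $C_*(T)$. Since $H_0(T)=\mathbb Z$, a bounded $T$-complex is finite as soon as its homotopy orbits have finitely generated total homology.

We need a known case of strong approximation off codimension two; compare [CX].

**Lemma 3.1.** *Let $r>n$ and $N>1$. Suppose that $r$ integral forms of positive degrees in $n$ variables have no common projective zero over $\bar{\mathbb F}_p$ for any $p\mid N$. They are congruent modulo $N$ to forms with this property for all primes.*

*Proof.* In the affine space of coefficients, the tuples with a common zero form a closed subscheme $Z$ whose generic fibre has codimension at least two. The given tuple $a$ lies in $Z$ modulo a finite set $S$ of primes.

Choose $b\equiv a\pmod N$ which avoids $Z$ modulo $S$ and for which the line through $a$ and $b$ misses $Z_{\mathbb Q}$. This is possible because congruence classes are Zariski dense. The line $a+t(b-a)$ meets $Z$ over finitely many primes. Take $t\equiv1$ at those in $S$ and $t\equiv0$ at the others. ∎

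By Proposition 2.5, $H^*(\tilde X;\mathbb Z)/\text{torsion}$ is an exterior algebra, and $\rho$ maps $\Gamma$ onto its lattice $Q$ of indecomposables. For any $g_1,\dots,g_r$ over a basis of $Q$, put $\Lambda=\bigotimes K(g_i)$. Then
$$A\simeq\Lambda\oplus\bigoplus_pA^{(p)}.\tag{3.2}$$
Here $A^{(p)}$ is the sum of those summands in Proposition 2.5 which contain a factor $M_w$. Indeed, $A^{(p)}$ accounts exactly for the $p$-torsion in the cohomology.

**Proposition 3.3.** *The coordinates and the $g_i$ can be chosen so that $\Lambda$ is a finite $T$-complex. If $\pi$ is a $2$-group, the $g_i$ can also be required to have the reductions of Proposition 2.5 for $p=2$.*

*Proof.* We may assume $\pi\ne1$. The complex $\Lambda$ is self-dual up to shift, and $H_T^*(\Lambda)$ is the Koszul homology of the $\kappa_i=\kappa(g_i)$. So we must arrange that these forms have no common zero modulo any prime.

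For a $2$-group, start with $g_i$ congruent modulo $2\Gamma$ to those of Proposition 2.5. This is possible because every basis of $Q/2$ lifts to a basis of $Q$.

Suppose $r>n$. We can add multiples of the $|C_j|y_j$ to $\kappa_i$ without changing $\rho(g_i)$. Since $\Lambda$ is a summand of $A$, the $\kappa_i$ and the $|C_j|y_j$ generate the kernel of $\mathbb F_p[y]\to H^*(X;\mathbb F_p)$. This ideal has $n$ generators. Select them from that list, including all $y_j$ with $p\nmid|C_j|$, and add powers of these $y_j$ to distinct unselected $\kappa_i$.

By the Chinese remainder theorem we can do this for all $p$ dividing $|\pi|$ at once. For a $2$-group no change is needed. Now apply Lemma 3.1 with $N=|\pi|^2$. This changes the $g_i$ only by elements of $|\pi|\Gamma$.

Suppose $r=n$. By Lemma 2.6, $\pi$ is an elementary abelian $p$-group. Transgression identifies $Q/p$ with the indecomposables of the ideal $(\lambda_j^{q_j})$. Choose the $\lambda_j$ so that these generators correspond to a basis of $Q$, and use them as the coordinates of $\pi\subset T$. After changing the $g_j$ by elements of $(y)\Gamma$, we have $\kappa_j=y_j^{q_j}$. ∎

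**Corollary 3.4.** *The space $X$ is homotopy equivalent to a finite Poincaré complex whose duality torsion lies in $SK_1(\mathbb Z\pi)$.*

*Proof.* As in [LST, §1], give each $T$-cell of $\Lambda$ the simple structure of a triangulation of the fibre $T/\pi$. Since $T$ is connected, equivalences of finite $T$-complexes are simple, and so are their restrictions to $\pi$. Duality on the manifold $T/\pi$ is simple as well. Hence the Koszul self-duality of $\Lambda$ is simple over $\mathbb Z\pi$. On cohomology it is the pairing of the exterior algebra, so over $\mathbb Q\pi$ it agrees with Poincaré duality.

Let $\pi_p$ be the $p$-part of $\pi$. Each $A^{(p)}$ is a perfect $\mathbb F_p\pi_p$-complex, of Euler characteristic zero because $r\ge2$. Its class in the relative group $K_0(\mathbb Z\pi\to\mathbb Q\pi)$ therefore vanishes. So it has a finite based model with trivial Reidemeister torsion.

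Thus (3.2) gives a finite based model of $A$ whose duality torsion vanishes in $K_1(\mathbb Q\pi)/\pm\pi$. Wall's finiteness theorem and the realization of Whitehead torsion give the required complex. ∎

## 4. The duality form

Let $\pi\ne1$ be a $2$-group. We use the notation of Section 2 for $p=2$, and a bar denotes reduction mod $2$. With the $g_i$ of Proposition 3.3, put $K_i=K(g_i)$, $k_i=|\rho(g_i)|$ and
$$K=\bigotimes_{j\le n}K_j,\qquad E=\bigotimes_{i>n}\Big(K_i\oplus\bigoplus_{w\in W_i}M_w\Big).$$
Then $A_2=K\otimes E=\Lambda\oplus A^{(2)}$ is a finite $T$-complex.

For $j\le n$, $\bar K_j$ is the cochain complex of $S^{k_j}\subset\mathbb C^{q_j}$, on which the $j$-th circle acts by scalars. The complex $\bar E$ is a sum of shifts of the trivial complex $\mathbb F_2$, which map to $\bar A$ by classes $c\in H'$.

A *functional* on a $\pi$-complex $N$ is an element of $H_m((N^\vee)_{h\pi})$. Functionals pull back along maps. The fundamental class is a functional $\int$ on $A$. A functional on a $T$-complex is *toral* if it is a transfer from $H_{m-n}((N^\vee)_{hT})$. This property is preserved by $T$-maps.

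For a $T$-complex $N$ of finite type over $\mathbb F_2$, functionals are linear forms on one degree of $H^*_\pi(N)=\bigoplus x_IH_T^*(N)$. Such a form is toral exactly when it vanishes on the summands with $I\ne\{1,\dots,n\}$. We call these $I$ *proper*. By (2.3), for reasons of degree:

**4.1.** *We have $\int x_Ih=0$ for $h\in H'$ and $I$ proper. We have $\int bh=0$ for $b\in B$ if $h$ is a product of elements of $D$ and fewer than $r-n$ elements of $U$.*

Let $\mathbb DN=(N\otimes N)_{h\Sigma_2}$ be the extended square. A functional on $\mathbb DN$ is a *visible form* in the sense of Weiss [We]. The cup product and $\int$ give a visible form $\varphi$ on $A_2$.

Put $\pi^j=\prod_{i\ne j}C_i$. The *$j$-th symmetrization* of a visible form is its image in
$$H_m\Big(\big((((N\otimes N)^\vee)_{hC_j})^{h\Sigma_2}\big)_{h\pi^j}\Big),$$
the group of visible forms for $\pi^j$ with coefficient ring $\mathbb ZC_j$.

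**Theorem 4.2.** *We have $\varphi=\varphi^{\rm tor}+\delta_1+\dots+\delta_n$, where $\varphi^{\rm tor}$ is toral and the $j$-th symmetrization of $\delta_j$ vanishes.*

The theorem follows from three lemmas.

**Lemma 4.3.** *There are $T$-maps $\theta_i:\mathbb DK_i\to K_i$ such that $\mathbb DK_i\to K_i\to A$ differs from the cup product by a map factoring through*
$$\mathbb D(\mathbb Z[-k_i])\simeq\bigoplus_{t\ge0}\mathbb F_2[2t-2k_i].$$

*Proof.* On the fibre of $\mathbb DK_i\to\mathbb D(\mathbb Z[-k_i])$, the unit laws define a map to $K_i$ compatible with the cup product. The obstruction to extending it is a map out of a sum of shifts of $\mathbb F_2$, so it is detected mod $2$. There it vanishes, because $\bar K_i$ is the cochain algebra of a $T$-sphere, with trivial action if $i>n$. ∎

The cup product on $A_2$ factors through $\bigotimes_{j\le n}\mathbb DK_j\otimes\mathbb DE$. Replace the product on $K_j$ by $\theta_j$, successively for $j=1,\dots,n$. Let $\delta_j$ be the difference of the forms before and after the $j$-th replacement.

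**Lemma 4.4.** *The $j$-th symmetrization of $\delta_j$ vanishes.*

*Proof.* Write $A_2=K_j\otimes N$ and $k=k_j$. By Lemma 4.3, $\delta_j$ is the Bockstein of a mod $2$ form pulled back from $\mathbb F_2[-k]\otimes\bar N$. The group $C_j$ acts trivially on $\bar N$, and $\pi^j$ acts trivially on $\bar K_j$. It therefore suffices that
$$\mathbb F_2[2k]_{hC_j}\longrightarrow C_*(S^k\times_{C_j}S^k;\mathbb F_2)$$
be $\Sigma_2$-equivariantly null. The source is a sum of trivial complexes $\mathbb F_2[2k+i]$ with $i\ge0$. For $i>0$ the map is null by dimension. For $i=0$ it is determined by its effect on top homology, which is multiplication by the even number $|C_j|$. ∎

The form $\varphi^{\rm tor}$ left after all replacements is pulled back, along a $T$-map, from the functional $\psi$ on $K\otimes\mathbb DE$ given by the cup product and $\int$.

**Lemma 4.5.** *The functional $\psi$ is toral.*

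*Proof.* Expand $E$ as a sum of tensor products $N=N_{n+1}\otimes\dots\otimes N_r$. Then $\mathbb DE$ is the sum of the $\mathbb DN$ and of products $N\otimes N'$ with $N\ne N'$.

Each $K\otimes N\otimes N'$ has a factor $M_w$. On it, $\psi$ is the linear form $c\mapsto\int wc$ on the mod $2$ cohomology of the other factors. Their $T$-cohomology maps into $H'$, so this form is toral by 4.1.

Let $\mathbb D'\subset\mathbb D$ use only the cells of $B\Sigma_2$ of dimensions zero and one. On $\mathbb D'N_i$ we factor the cup product as
$$\mathbb D'N_i\to\mathbb DN_i\to N_i^\natural\to A,$$
with the middle arrow a $T$-map. There are two cases.

* If $N_i=K_i$, Lemma 4.3 allows us to take $N_i^\natural=K_i\oplus M_u$, with $M_u$ the summand $t=0$. Evaluating mod $2$ on the cup-one square of the generator gives $u\in Sq_1\xi_i+\mathbb F_2[y]\xi_i$.
* If $N_i=M_w$, the Bockstein is exact on the mod $2$ cohomology of $\mathbb DM_w$, because $|w|$ is odd. So $\mathbb DM_w$ is a sum of shifts of $\mathbb F_2$. The image of $\mathbb D'M_w$ is spanned by $w\otimes\beta w$ and the cup-zero and cup-one squares of $w$ and $\beta w$. It lies in three summands $M_u$, with $u=w\beta w$, $Sq_1w$ and $Sq_2\beta w$. Let $N_i^\natural$ be their sum.

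Induction on degree and Lemma 1.1(2) show that $D$ is closed under Steenrod squares. By (2.3), all these classes $u$ therefore lie in $D+U+\sum Dx_i$. So do $1$, $\xi_i$ and $\beta u$.

Consider $\int$ on a summand of $K\otimes\bigotimes N_i^\natural$. If the summand has a factor $M_u$, we must evaluate $\int$ on $x_I$, times a polynomial in $y$, times $r-n$ such classes. Terms involving $\sum Dx_i$ vanish by the second assertion of 4.1. The others vanish for proper $I$ by the first.

The only other possible summand is $\Lambda$. Here $(\Lambda^\vee)_{hT}$ is bounded, and $(\Lambda^\vee)_{h\pi}$ has no homology above $m$. The Serre spectral sequence with fibre $T/\pi$ shows that the transfer is onto in degree $m$.

We have thus found a toral functional $\psi^\natural$ on $K\otimes\mathbb DE$ which agrees with $\psi$ on $K\otimes\mathbb D'E$. The difference is consequently divisible by the generator $\hat\beta a$ of $H^2(\Sigma_2;\mathbb Z)$, where $a\in H^1(\Sigma_2;\mathbb F_2)$. So there is a mod $2$ linear form $\varepsilon$ with
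$$\psi-\psi^\natural=\hat\beta(a\varepsilon),\qquad\bar\psi-\bar\psi^\natural=a^2\varepsilon.$$
It remains to show that $a\varepsilon$ is toral.

Split $\bar E$ into one-dimensional summands with classes $c\in H'$. Multiplication by $a$ kills the forms on the mixed summands of $\mathbb D\bar E$. On the extended square belonging to $c$, it shifts the cup-$i$ components injectively. It is therefore enough to show that $\bar\psi$ is toral on that extended square.

There its components are $b\mapsto\int b\,Sq_ic$ for $b\in B$. The Wu classes of $X$ vanish [BS], so
$$\int b\,Sq(c)=\int Sq^{-1}(b)\,c.$$
The span of the $x_I\mathbb F_2[y]$ with $I$ proper is invariant under $Sq$. Hence this expression vanishes on it by 4.1. ∎

Theorem 4.2 follows.

## 5. Assembly from cyclic factors

We now determine what the terms of Theorem 4.2 can contribute to a surgery obstruction. The group $\pi=C_1\times\dots\times C_n$ is still a $2$-group.

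For a space $Y$ and a ring with involution $R$, the quadratic and visible assembly maps form a homotopy cartesian square; see [We], [R, §15], [WW] and [LNS, §7]. Let $\mathbf S(Y;R)$ be their common cofibre, using finite complexes and periodic spectra. Put $\mathbf S(Y)=\mathbf S(Y;\mathbb Z)$.

The quadratic theory of a connected $Y$ is $\mathbf L^h(R\pi_1Y)$, by the $\pi$-$\pi$ theorem [LNS, §7]. The Shaneson splitting gives $\mathbf S(Y)=0$ for a torus $Y$.

Let $\mathcal S\subset\pi_m\mathbf S(B\pi)$ be the sum of the images of the groups $H_m(B\pi^j;\mathbf S(BC_j))$. One obtains the same subgroup from $H_m(B\pi;\mathbf S(BC_j))$ by multiplication. Hence $\mathcal S$ is preserved by homomorphisms which send each cyclic factor into a cyclic factor.

**Lemma 5.1.**

1. *If two non-degenerate visible forms on a finite $\pi$-complex have the same $j$-th symmetrization, the difference of their classes lies in $\mathcal S$.*
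2. *The class of a non-degenerate toral form on a finite $T$-complex lies in $\mathcal S$.*

*Proof.* (1) The difference dies in $\mathbf S(B\pi^j;\mathbb ZC_j)$. The quadratic description shows that the fibre of $\mathbf S(B\pi)\to\mathbf S(B\pi^j;\mathbb ZC_j)$ is $B\pi^j_+\wedge\mathbf S(BC_j)$.

(2) Pulling back local systems and transferring forms gives a map $\Sigma^n\mathbf S(BT)\to\mathbf S(B\pi)$, and our class is in its image. Let $T^j$ be the product of all circles except the $j$-th. By the $\pi$-$\pi$ theorem, $\mathbf S(BT)\simeq\Sigma BT\wedge\mathbf L(\mathbb Z)$. Its homotopy is therefore generated by that of the spectra $BT^j_+\wedge\mathbf S(BS^1)$.

On the $j$-th of these, transfer first along the torus $Y=T^j/\pi^j$. By naturality, the result comes from the homotopy colimit over $BT^j$ of
$$\mathbf S(Y\times BS^1)\simeq Y_+\wedge\mathbf S(BS^1).$$
This colimit is $B\pi^j_+\wedge\mathbf S(BS^1)$. The remaining circle transfer maps it to $B\pi^j_+\wedge\mathbf S(BC_j)$. ∎

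**Theorem 5.2.** *Let $x\in L^h_m(\mathbb Z\pi)$ come from a torsion element of $L'_m(\mathbb Z\pi)$. If its image in $\pi_m\mathbf S(B\pi)$ lies in $\mathcal S$, then $x$ is assembled.*

*Proof.* We localize all spectra at $2$. The coordinate projections split all groups and spectra into cross-effects, indexed by subsets of the factors. The hypotheses pass to the components of $x$. So assume that $x$ lies in the top cross-effect. By Theorem 0.3(3), assume also $n\ge2$ and $m\not\equiv2\pmod4$.

Let $\tilde{\mathbf L}$ denote reduced $L^h$-theory, and put
$$Z_0=\bigwedge_iBC_i\wedge\mathbf L(\mathbb Z),\qquad Z_j=\bigwedge_{i\ne j}BC_i\wedge\tilde{\mathbf L}(\mathbb ZC_j).$$
Let $Z$ be the homotopy pushout of the $n$ assembly maps $Z_0\to Z_j$. The hypothesis says that $x$ comes from $\pi_mZ$.

*Step 1. For $n\ge2$, the map $Z\to\mathbf L^h(\mathbb Z\pi)$ lifts to $\mathbf R(\pi)$.*

We adapt the use of a quadratic extension in [HMTW]. Let $\mathbf M(G)$ be the $L$-spectrum of $\hat{\mathbb Z}_2G$ with torsions in $\hat{\mathbb Z}_2^\times(\mathbb ZG)^\times$. On reduced parts, the fibre of $\mathbf L^h(\mathbb ZG)\to\mathbf M(G)$ is $\mathbf R(G)$.

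Reduction modulo the radical gives $\mathbf L^h(\hat{\mathbb Z}_2G)\simeq\mathbf L^h(\hat{\mathbb Z}_2)$. By the Rothenberg sequence, the reduced part of $\mathbf M(G)$ is the Tate spectrum of
$$(\hat{\mathbb Z}_2G)^\times/\hat{\mathbb Z}_2^\times(\mathbb ZG)^\times.$$
This is a discrete module, so the assembly action of a classifying space on it is canonically trivial.

Form $Z$ with $\mathbf M$ in place of $\mathbf L^h$. Each map from $Z_j$ to the top cross-effect of $\mathbf M(\pi)$ then has a canonical null-homotopy. We must show that these agree on $Z_0$.

Repeat the construction for $O=\hat{\mathbb Z}_2[\zeta_3]$, with its Galois involution and torsions in $O^\times G$. The trace transfer is compatible with the null-homotopies. It is an equivalence on $Z_0$. Indeed, $L^h_*(O)$ and $L^h_*(\hat{\mathbb Z}_2)$ are $\mathbb Z/2$ in even degrees and zero in odd degrees, and a rank one form transfers to a form of Arf invariant one.

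The group $(O\pi)^\times$ has trivial Tate cohomology, since its radical filtration has as quotients $\mathbb F_4^\times$ and $\mathbb F_4$-spaces with semilinear involution. The subgroup $O^\times\pi$ has no cross-effects of order at least two. Hence the target for $O$ is contractible, and the null-homotopies agree.

For odd $m$, Theorem 0.3(4) now gives $x=0$. So let $m\equiv0\pmod4$. By Theorem 0.3(3) we may assume $n\ge3$.

*Step 2. Reduction to $\pi=(\mathbb Z/2)^3$.*

By Theorem 0.3(4), $x$ comes from the torsion in the top cross-effect of $\pi_m\mathbf R(\pi)$. This is a group $\mathbb Z/2$, attached to the real character which is non-trivial on every factor.

Map $\pi$ onto $(\mathbb Z/2)^3$, sending each factor onto a factor. This is an isomorphism on these groups $\mathbb Z/2$. For $(\mathbb Z/2)^3$, the group injects into $L_0^h$ by Theorem 0.3(3) and (4). So it suffices to prove $x=0$ in that case.

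*Step 3. The group $\pi_mZ$ is generated by the three pushouts which use only two of the $Z_j$.*

Let $N_j$ be the kernel of $\pi_{m-1}Z_0\to\pi_{m-1}Z_j$. We need that every relation $k_1+k_2+k_3=0$ with $k_j\in N_j$ is a sum of two-term relations. Equivalently, $N_1,N_2,N_3$ must generate a distributive lattice.

Our spectra and assembly maps are modules over $H\mathbb Z_{(2)}[t^{\pm1}]$ with $|t|=4$; see [TW, HLN]. We may thus treat them as $4$-periodic chain complexes. For $C=\mathbb Z/2$ we have [W1, §13A]
$$\mathbf L(\mathbb Z)=\mathbb Z_{(2)}\oplus\mathbb F_2[2],\qquad\tilde{\mathbf L}(\mathbb ZC)=\mathbb Z_{(2)}\oplus\mathbb F_2[3].$$

The $\rho$-invariant of a homotopy $\mathbb RP^{4k+3}$ is eight times its Browder–Livesay invariant [W1, §14D]. This gives a retraction of $\pi_0\mathbf S(BC)$ onto the reduced group $\tilde L_0$. Hence the reduced assembly map factors through the summand $\mathbb F_2[3]$.

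By Theorem 0.3(2), this map vanishes on $BC\wedge\mathbb Z_{(2)}$. On $BC\wedge\mathbb F_2[2]$ it is evaluation on the generator $s\in H^1(C;\mathbb F_2)$, plus an Ext term. The latter is the Bockstein of evaluation on a series $f$ in positive powers of $s^4$.

The annihilator of $N_j$ therefore consists of the series
$$s_ju+f(s_j)\,\beta u.$$
Here $u$ is a series in the other two variables, divisible by both, whose degrees are divisible by four. Distributivity passes to annihilators, so consider a relation $\sum_j\big(s_ju_j+f(s_j)\beta u_j\big)=0$.

If $f=0$, the annihilators are spanned by monomials and the claim is clear. Let $f\ne0$. A monomial of $u_j$ with odd exponents has exponents $1$ and $3$ modulo $4$. It contributes monomials whose exponents are $0,2,3$ modulo $4$, in an order which determines $j$. Nothing else can cancel them, so all exponents in the $u_j$ are even. The relation becomes $\sum s_ju_j=0$, and parity forces $u_j=0$. This proves Step 3.

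*Step 4. The pushout of $Z_1\leftarrow Z_0\to Z_2$ contributes zero.*

Apply Step 1 to $G=C_1\times C_2$. The map from this pushout then factors through
$$BC_3\wedge\mathbf R(G)\longrightarrow\mathbf R(\pi).$$
In degree $m$, the free summands of $\mathbf R(G)$ contribute only groups $\tilde H_{4k}(C_3;\mathbb Z)=0$. The torsion summands come from the Tate spectrum of the discrete module $K_1(\hat{\mathbb Q}_2G)/\pm G$, on which the reduced action of $BC_3$ is null. So the map vanishes on $\pi_m$.

The other two pushouts are treated in the same way, and $x=0$. ∎

## 6. The surgery obstruction

In this section we combine the preceding results.

**Lemma 6.1.** *Let $\pi\ne1$ be a $2$-group and $r\ge2$. The image of the visible signature of $X$ in $\pi_m\mathbf S(B\pi)$ lies in $\mathcal S$.*

*Proof.* The form $\varphi$ is non-degenerate on $A_2$. Indeed, $A_2$ is all of $A$ at the prime $2$, and it computes cohomology modulo torsion at odd primes. The class of $(A_2,\varphi)$ lies in $\mathcal S$ by Theorem 4.2 and Lemma 5.1.

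The orthogonal complement is a sum of $\ell$-torsion complexes for odd primes $\ell$. Each has trivial action, and its cohomology is $\operatorname{im}\beta\subset H^*(\tilde X;\mathbb F_\ell)$.

There are $n$ rational generators in the degrees $2q_j-1$, with the $q_j$ powers of $2$. By the proof of Proposition 2.5 and the remark after it, they split off exterior tensor factors of the differential algebra $H^*(\tilde X;\mathbb F_\ell)$. If $\xi$ is one of them, $\xi\cdot\operatorname{im}\beta$ is a Lagrangian for the linking form.

Realize it by a direct summand $P$. The form on $P$ has only an Ext component. Since $2$ is invertible, this can be removed by changing the inclusion.

The class of $P$ in $K_0(\mathbb Z\pi)$ is a multiple of $[\mathbb Z/\ell]$. If $n\ge2$, a second exterior factor makes the multiple zero. If $\pi=\langle g\rangle$ is cyclic, then $\mathbb Z/\ell=\mathbb Z\pi/(1+g+\dots+g^{\ell-1})$ has class zero. So $P$ is a finite Lagrangian, and the complement contributes nothing. ∎

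*Proof of Theorem 0.1.* A quasi-finite H-space is homotopy equivalent to the product of a torus and a quasi-finite H-space with finite fundamental group. So let $\pi$ be finite. In rank zero $X$ is contractible. In rank one it is $S^3$, $S^7$, $\mathbb RP^3$ or $\mathbb RP^7$ up to homotopy [B5]. Assume $r\ge2$, so that $m\ge6$.

By Corollary 3.4, $X$ is a finite, weakly simple Poincaré complex. Its Spivak fibration is trivial, so there is a degree one normal map $f:M\to X$ from a stably framed manifold. Let $\sigma\in L'_m(\mathbb Z\pi)$ be its obstruction.

The multisignatures of $M$ and $X$ vanish. For $M$ this holds because it is a closed manifold of signature zero. For $X$ it holds because $H^*(\tilde X;\mathbb Q)$ is exterior with trivial action. By Theorem 0.3(1), $\sigma$ is induced from a $2$-primary torsion class $\sigma_2\in L'_m(\mathbb Z\pi_2)$, where $\pi_2$ is the Sylow $2$-subgroup.

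We claim that $\sigma_2$ is assembled in $L^h$. This is clear if $\pi_2=1$. Otherwise let $X_2$ be the covering with fundamental group $\pi_2$, which is again a quasi-finite H-space. The obstruction of the covering of $f$ is the odd multiple $[\pi:\pi_2]\,\sigma_2$.

Its symmetrization is the difference of the visible signatures of a closed manifold and of $X_2$, and the first of these is assembled [R]. By Lemma 6.1, its image in $\pi_m\mathbf S(B\pi_2)$ lies in $\mathcal S$. Theorem 5.2 proves the claim.

The maps $H_j(X;\mathbb Z/2)\to H_j(\pi;\mathbb Z/2)$ are onto for $j\le2$. By Theorem 0.3(2) and $m\ge6$, the $L^h$-obstruction of $f$ is therefore the assembly of a class in $H_m(X;\tau_{\ge6}\mathbf L(\mathbb Z))$.

Change the normal invariant by the Poincaré dual of the negative of this class [R, §§17–18]. The new obstruction vanishes. The change factors through the $5$-connected cover of $G/TOP$, so it lifts to $G/PL$. Surgery now produces a closed PL manifold homotopy equivalent to $X$. ∎
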